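# Large deviations for the harmonic chain with velocity flips

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the large deviation principle (LDP), in the diffusive scale, for the energy profile and the integrated energy current of a pinned harmonic chain with random velocity flips. The upper and lower bounds match on all paths, for every positive pinning and flip rate. The rate function is the one predicted by macroscopic fluctuation theory. The proof goes through exponential tightness and the local LDP. Its main point is that concentrations of energy, although only exponentially unlikely, do not contribute to the current.

## 1. Introduction

Let $N$ be a large integer and $\omega,\gamma>0$. Let $z_t=(q_x(t),p_x(t))$, $x\in\mathbb Z/N\mathbb Z$, $t\le T$, solve
$$
dq_x=N^2p_x\,dt,\qquad dp_x=N^2F_x\,dt-2p_x(t-)\,d\mathcal N_x(\gamma N^2t),\tag{1.1}
$$
where $F_x=q_{x+1}+q_{x-1}-cq_x$, $c=2+\omega^2$, and the $\mathcal N_x$ are independent standard Poisson processes. The energy of a site and the current through a bond are
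$$
e_x=\tfrac12p_x^2+\tfrac{\omega^2}2q_x^2+\tfrac14\sum_\pm(q_{x\pm1}-q_x)^2,\qquad
j_x=-\tfrac12(p_x+p_{x+1})(q_{x+1}-q_x).
$$
They satisfy $\dot e_x=N^2(j_{x-1}-j_x)$. Since (1.1) is linear, we may choose units in which the total energy $\mathcal E=\sum_xe_x$ is of order one.

The slow variable of the system is the measure $\pi^N_t=\sum_xe_x(z_t)\delta_{x/N}$ on $\mathbb T=\mathbb R/\mathbb Z$. It converges in probability to a solution of
$$
\partial_t\rho=D\,\partial_u^2\rho,\qquad D=\frac\alpha{4\gamma},\qquad \alpha+\alpha^{-1}=c,\quad 0<\alpha<1.\tag{1.2}
$$
This law of large numbers was obtained recently by Komorowski, Olla and Simon [12]; see [15], [17] for earlier work. We study the large deviations from it.

To record the energy and the current together, let $M^N_0$ be the primitive on $\mathbb R$ of the periodic measure $\pi_0^N$, normalized by $\int_0^1M_0^N\,du=0$. Put
$$
M^N_t(u)=M_0^N(u)-N^2\int_0^tj_{\lfloor Nu\rfloor}(z_s)\,ds .
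$$
Then $\partial_uM^N_t=\pi_t^N$. The process $M^N$ takes values in the space $\mathbb C$ of continuous maps $t\mapsto M_t\in L^1_{\rm loc}(\mathbb R)$ such that $M_t$ is nondecreasing, $M_t(u+1)-M_t(u)$ equals a constant $\mathcal E$, and $\int_0^1M_0\,du=0$. We write $\pi_t=\partial_uM_t$ and use the metric
$$
\mathrm d(M,M')=\sup_{t\le T}\|M_t-M_t'\|_1+|\mathcal E-\mathcal E'|,
$$
where $\|\cdot\|_1$ is the norm of $L^1(0,1)$.

The family $(M^N)$ obeys the LDP with rate function $I$ if the level sets of $I$ are compact and, for every open set $O$ and closed set $F$,
$$
\varliminf_N\frac1N\log\mathsf P(M^N\in O)\ge-\inf_OI,\qquad
\varlimsup_N\frac1N\log\mathsf P(M^N\in F)\le-\inf_FI .
$$

For purely stochastic dynamics, results of this kind go back to Donsker and Varadhan [6] and to Kipnis, Olla and Varadhan [11]. Macroscopic fluctuation theory [3] predicts that, for a general diffusive system, a density $\rho$ with current $j$ has cost
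$$
\int_0^T\!\!\int\frac{(j+D(\rho)\partial_u\rho)^2}{4\chi(\rho)}\,du\,dt .\tag{1.3}
$$
For the chain (1.1), Bernardin, Kannan, Lebowitz and Lukkarinen [2] identified the mobility as $\chi(\rho)=D\rho^2$. The derivation of (1.3) has remained conditional on a control of high energies; see Bernardin [1].

The same functional was found by Bertini, Gabrielli and Lebowitz [4] for the Kipnis–Marchioro–Presutti model. For that model Heydecker [10] proved the lower bound on smooth positive paths. He also showed that paths of finite cost can become singular in dimension one and can jump in higher dimensions. A matching upper bound is not obtained there.

There are three difficulties in proving (1.3) for the chain. The flips do not exchange energy between sites, so their Dirichlet form gives no direct two-block estimate. A single site carries a finite fraction of the energy with probability $\mathrm e^{-O(N)}$, so the microscopic mobility, which is quartic, cannot be truncated by a static estimate. Finally, (1.3) is not convex, so mollification need not approximate a rough path together with its cost.

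We treat the first difficulty with a test function that depends on the energy of intervals. For the second we show that a concentration of energy cannot have exponentially decaying tails. To displace it, one must therefore move many separate layers of its tail, and each layer has its own entropy cost. For the third we make a regular path follow the rough one by a bounded feedback.

Section 2 contains the assumptions and the main result. Section 3 describes the scheme of proof and gives the averaging estimates. Exponential tightness is proved in Section 4, and the two local bounds in Sections 5 and 6. Section 7 completes the proof. Technical lemmas are in the Appendix.

## 2. Assumptions. Main result

**1.** We assume the following.

**(A.1)** The numbers $\omega,\gamma,T$ are positive and do not depend on $N$.

**(A.2)** The initial state $z_0$ is independent of the Poisson processes and has the local Gibbs density $\mathrm{const}\cdot\exp\{-N\sum_xe_x/\theta(x/N)\}$, where $\theta$ is a positive continuous function on $\mathbb T$.

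**2.** For a finite measure $\pi$ on $\mathbb T$, with $\rho$ the density of its absolutely continuous part, put
$$
I_0(\pi)=\int\frac{d\pi}{\theta}-1-\int\log\frac\rho\theta\,du .
$$
Suppose that $M\in\mathbb C$ has a density $\rho=\partial_uM\in L^2([0,T]\times\mathbb T)$ and that, in the sense of distributions,
$$
\partial_tM=D\,\partial_u^2M-\rho g\qquad\text{for some }g\in L^2([0,T]\times\mathbb T).\tag{2.1}
$$
Take $g=0$ on $\{\rho=0\}$ and put
$$
I(M)=I_0(\pi_0)+\frac1{4D}\int_0^T\!\!\int g^2\,du\,dt .\tag{2.2}
$$
For all other $M$ put $I(M)=\infty$. Since the current is $-\partial_tM$, the second term in (2.2) is (1.3) with $\chi(\rho)=D\rho^2$.

**Theorem 2.1.** *Under (A.1) and (A.2), the family $(M^N)$ obeys the LDP in $(\mathbb C,\mathrm d)$ with rate function (2.2).*

**3.** We note two consequences. Measures carry the weak topology, and their paths the topology of uniform convergence.

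**Corollary 2.1.** *The family $(\pi^N)$ obeys the LDP with rate function*
$$
I_0(\pi_0)+\frac1{4D}\inf\big\{\|g\|_{L^2}^2:\ \partial_t\rho=D\partial_u^2\rho-\partial_u(\rho g)\big\}
$$
*if $\pi$ has a density $\rho\in L^2([0,T]\times\mathbb T)$, and $\infty$ otherwise.*

**Corollary 2.2.** *The probability that $\pi^N$ lies outside a given neighbourhood of the solution of (1.2) with initial value $\theta$ is exponentially small in $N$.*

## 3. Preliminaries

**1.** The family $(M^N)$ is *exponentially tight* if for every $a$ there is a compact set whose complement has probability at most $\mathrm e^{-aN}$ for large $N$. It obeys the *local LDP* with function $I$ if, for every $M$,
$$
\lim_{\delta\to0}\varlimsup_N\frac1N\log\mathsf P(\mathrm d(M^N,M)\le\delta)=\lim_{\delta\to0}\varliminf_N\frac1N\log\mathsf P(\mathrm d(M^N,M)\le\delta)=-I(M).
$$

**Proposition 3.1.** *Exponential tightness and the local LDP imply the LDP with the same function $I$.*

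See [5, Theorem 4.1.11 and Lemma 1.2.18], and Liptser [14] for this scheme in systems with two time scales. Until Section 7 we take $\theta\equiv1$, so that $z_t$ is stationary under $\mathsf P$.

**2.** Put $A_x=p_x\partial_{q_x}+F_x\partial_{p_x}$ and $A=\sum_xA_x$. Let $\sigma_x$ change the sign of $p_x$, and let $\nabla_xG=G\circ\sigma_x-G$. The generator of (1.1) is $N^2(A+\gamma\sum_x\nabla_x)$. A function is *even* if it is invariant under every $\sigma_x$, and *$x$-odd* if it changes sign under $\sigma_x$. Configurations are extended periodically to $\mathbb Z$.

Define
$$
w_x=\tfrac12(q_xp_{x+1}-p_xq_{x+1}),\quad \phi_x=\tfrac12(q_x^2-q_{x-1}q_{x+1}),\quad\zeta_x=\tfrac12p_x(q_{x-1}-q_{x+1}).
$$
These functions and $j_x$ are $O(e_x+e_{x+1})$. Direct computation gives the fluctuation–dissipation relations (compare [2])
$$
j_x=w_x-\tfrac14A(q_{x+1}^2-q_x^2),\qquad Aw_x=\phi_x-\phi_{x+1},\qquad\sum_y\nabla_yw_x=-2w_x.\tag{3.1}
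$$
Let $\langle\cdot\rangle$ be the Gibbs measure on $\mathbb Z$ at temperature one. It is Gaussian and ergodic, with $\langle q_0q_x\rangle=\alpha^{|x|}/(\alpha^{-1}-\alpha)$. Hence
$$
\langle e_0\rangle=1,\qquad\langle w_0\rangle=0,\qquad\langle\phi_0\rangle=\langle\zeta_0^2\rangle=\alpha/2.\tag{3.2}
$$

**3.** A sequence of laws $\mathsf Q_N$ of $(z_t)$, with $N$ in an infinite set, is *admissible* if for some $K$
$$
\mathrm{Ent}(\mathsf Q_N|\mathsf P)\le KN\quad\text{and}\quad\mathcal E\le K\ \ \mathsf Q_N\text{-a.s.}
$$
Here Ent is the relative entropy. We write $\mathsf E$ for expectation under $\mathsf Q_N$.

Let $U\subset[0,T]$ be a union of a fixed number $n$ of non-overlapping intervals, and put
$$
[f]=N\,\mathsf E\int_Uf(z_t)\,dt .
$$
In Sections 3 and 4 the intervals may depend on $N$. The function $f$ may change from one interval to the next. All functions are considered on $\{\mathcal E\le K\}$, and $o(1)$ refers to $N\to\infty$. Constants $C$ may depend on $\omega,\gamma,T,K$, but not on $U$.

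**Lemma 3.1.** *If the $v_x$ are bounded and $x$-odd, then*
$$
\Big|\Big[\sum_xv_x\Big]\Big|\le C\Big[\sum_xv_x^2\Big]^{1/2}.\tag{3.3}
$$
*If $G\in C^1$ and $|\nabla_xG|\le b$ for all $x$, then for every $\lambda>0$*
$$
|[AG]|\le\frac K\lambda+\gamma\lambda\mathrm e^{\lambda b}\Big[\sum_x(\nabla_xG)^2\Big]+\frac{2n}N\sup|G|.\tag{3.4}
$$

*Proof.* We use forward and backward martingales, as in [16]. For bounded $b_x$, let $\Sigma(b)$ be the sum of $b_x(z_{t-})$ over all flips $(t,x)$ with $t\in U$. The random variable
$$
\exp\Big\{\Sigma(b)-\gamma N^2\int_U\sum_x(\mathrm e^{b_x}-1)\,dt\Big\}\tag{3.5}
$$
has $\mathsf P$-mean one. Under $\mathsf P$ the reversed process has generator $N^2(-A+\gamma\sum\nabla_x)$. So the mean is still one if $b_x$ is replaced by $b_x\circ\sigma_x$ in the integral. The entropy inequality gives
$$
\frac{\mathsf E\Sigma(b)}N\le K+\gamma\Big[\sum_x(\mathrm e^{b_x}-1)\Big],\qquad
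\frac{\mathsf E\Sigma(b)}N\le K+\gamma\Big[\sum_x(\mathrm e^{b_x\circ\sigma_x}-1)\Big].
$$

Let $\sinh b_x=-\lambda v_x$ with $\lambda\in\mathbb R$. Add the first inequality for $b$ to the second for $-b$. Since $\mathrm e^{b_x}-1\le-\lambda v_x+\lambda^2v_x^2/2$, optimizing in $\lambda$ gives (3.3).

For (3.4), add both inequalities with $b_x=\pm\lambda\nabla_xG$. On each interval, the sum of the jumps of $G(z_t)$ is its increment minus $N^2\int AG\,dt$. ∎

**4.** The next lemma averages the fast variables. We write $g_x$ for the translate by $x$ of a local function $g$.

**Lemma 3.2.** *Let $g$ be local, continuous and positively homogeneous of degree $2a$, where $a\in\{1,2\}$, and let $\langle g\rangle=0$. For every $\eta>0$ there are $\delta>0$ and $C'$ with the following property. Let the $W_x$ be even $C^1$ functions, and let $\widehat W_x\ge|W_x|$ satisfy*
$$
|AW_x|\le\delta\widehat W_x,\qquad\widehat W_{x\pm1}\le(1+\delta)\widehat W_x,\qquad\widehat W_xe_x^a\le b .
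$$
*If $X=\sum_x\widehat W_xe_x^a$ is bounded uniformly in $N$, then*
$$
\Big|\Big[\sum_xW_xg_x\Big]\Big|\le\eta[X]+C'b+o(1).
$$

*Proof.* Insert the decomposition of Lemma A.1, with accuracy $\eta/8$. For small $\delta$, the weight $\widehat W$ changes by at most a factor 2 over the range of the functions involved. So the remainder contributes at most $\eta X/4$.

The function $G=\sum_xW_xf_x$ satisfies
$$
\Big|AG-\sum_xW_xAf_x\Big|\le C'\delta X,\qquad|\nabla_yG|\le C'b,\qquad\sum_y(\nabla_yG)^2\le C'bX .
$$
The odd terms, grouped by site, obey the last bound as well. Apply (3.4) with $\lambda$ a small multiple of $1/b$, and apply (3.3) followed by Young's inequality. ∎

**5.** Fix a large $\ell$. Let $k(x)$ be the probability on $\mathbb Z$ proportional to $\mathrm e^{-|x|/\ell}$. Write $\bar f=k*f$ and $r=\bar e$.

Let $0<h\le1/4$, and let $\mathrm{av}_d$ denote the average over integers $hN<|d|\le2hN$. Put
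$$
m_{x,d}=\sum_{x\wedge(x+d)<y\le x\vee(x+d)}r_y,\qquad\varrho_{x,d}=r_x+r_{x+d}.
$$
Both are invariant under $(x,d)\mapsto(x+d,-d)$. For large $N$,
$$
|m_{x,d}-m_{x-1,d}|\le\varrho_{x,d}\le Cm_{x,d}/\ell\le m_{x,d}/2,\qquad Am_{x,d}=\operatorname{sgn}(d)(\bar\jmath_x-\bar\jmath_{x+d}).\tag{3.6}
$$
For a level $\mu>0$ put $s_{x,d}=1+m_{x,d}/\mu$ and
$$
\mathcal A_\mu=\mathrm{av}_d\sum_x\frac{(r_{x+d}-r_x)^2}{s_{x,d}^3},\qquad
\mathcal B_\mu=\mathrm{av}_d\sum_x\frac{\varrho_{x,d}^2}{s_{x,d}^3},\qquad
\mathcal C=\mathrm{av}_d\sum_xr_xr_{x+d}.
$$
The following two-block estimate rests on a two-point test function, a device used by Varadhan [18].

**Lemma 3.3.** *For $\eta>0$ and $\ell\ge\ell(\eta)$ there is a constant $C'$, independent of $\mu,h,U$, such that*
$$
[\mathcal A_\mu]\le\eta[\mathcal B_\mu]+C'\mu^2+o(1).
$$

*Proof.* Put
$$
G=\mu\,\mathrm{av}_d\sum_x\operatorname{sgn}(d)\,s_{x,d}^{-2}(\bar w_{x+d}-\bar w_x),\qquad
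v_x=\mathrm{av}_d\,s_{x,d}^{-2},\qquad V_x=\mathrm{av}_d\,s_{x,d}^{-3}\varrho_{x,d}.
$$
Note that $V_x\le\mu v_x$. Use (3.1), (3.6) and summation by parts in $x$ to get
$$
AG=2\,\mathrm{av}_d\sum_xs_{x,d}^{-3}\Big\{(\bar\jmath_{x+d}-\bar\jmath_x)(\bar w_{x+d}-\bar w_x)-\big(1+O(\ell^{-1})\big)(r_{x+d}-r_x)(\bar\phi_{x+d}-\bar\phi_x)\Big\}.
$$
Therefore, with $C$ independent of $\ell$,
$$
|AG+\alpha\mathcal A_\mu|\le C\mathcal B_\mu/\ell+C\sum_xV_x\big(|\bar\phi_x-\tfrac\alpha2r_x|+|\bar w_x|\big).\tag{3.7}
$$

Let
$$
f=\Big|\frac1l\sum_{y=1}^l\big(\phi_y-\tfrac\alpha2e_y\big)\Big|+\Big|\frac1l\sum_{y=1}^lw_y\Big|,\qquad g=f-\langle f\rangle e_0 .
$$
By (3.2) and the ergodic theorem, $\langle f\rangle$ is arbitrarily small for large $l$. The factor in parentheses in (3.7) is at most $\bar g_x+(\langle f\rangle+Cl/\ell)r_x$.

Apply Lemma 3.2 with $W=\widehat W=\bar V$. Here $X=\sum_xV_xr_x=\mathcal B_\mu/2\le C\mu$. We may take $\delta=C/\ell$, because $|Ar_x|\le Cr_x/\ell$ and $|As_{x,d}|\le Cs_{x,d}/\ell$. By Lemma A.2(iv) we may take $b=C_\ell\mu^2$. Thus, for any $\eta'>0$, choosing $l$ and then $\ell$ large bounds the bracket of the right side of (3.7) by $\eta'[\mathcal B_\mu]+C'\mu^2+o(1)$.

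Finally, $|G|\le C\mu$ and $|\nabla_yG|\le C\mu e_y\bar v_y$. By Lemma A.2(iv),
$$
|\nabla_yG|\le C_\ell\mu^2,\qquad\sum_y(\nabla_yG)^2\le C_\ell\mu^2\mathcal B_\mu .
$$
Inequality (3.4), with $\lambda$ a small multiple of $\mu^{-2}$, bounds $|[AG]|$ in the same way. ∎

Fix $\ell_*=\ell(1/2)$. Since $\mathcal B_\mu\le\mathcal A_\mu+4\mathcal C$, for $\ell=\ell_*$ we get
$$
[\mathcal B_\mu]\le C\mu^2+8[\mathcal C]+o(1),\qquad[\mathcal C]\le C|U|/h.\tag{3.8}
$$
The second bound follows from $\mathcal E\le K$. Take $\mu=1$, $h=1/4$ and $U=[0,T]$. Then $s_{x,d}\le1+K$ and $e_x\le Cr_x$, so
$$
\Big[\sum_xe_x^2\Big]\le C.\tag{3.9}
$$

## 4. Exponential tightness in $\mathbb C$

**Theorem 4.1.** *The family $(M^N)$ is exponentially tight.*

The proof rests on the next lemma, which will also give absolute continuity in time of the limiting paths. In this section $\ell=\ell_*$.

**Lemma 4.1.** *Every admissible sequence has a subsequence along which the following holds. For each $\eta>0$ there is $C_\eta$ such that, for all $h\le1/C_\eta$ and all $U=\bigcup_{i\le n}[t_i',t_i'']$,*
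$$
\varlimsup_N\sum_{i\le n}\big\|\mathsf E(M^N_{t_i''}-M^N_{t_i'})\big\|_1\le\eta+C_\eta\Big(nh+\varlimsup_N[\mathcal C]^{1/2}\Big).
$$

*Proof.* Take the subsequence of Lemma A.4 and put
$$
\xi_y^\mu=\frac{e_y}\mu\,\mathrm{av}_d\sum_{x\in\mathbb Z}k(x-y)\,\mathbf 1\{m_{x,d}\le2\mu\}.\tag{4.1}
$$
Fix a large integer $L$. Choose levels $\mu_1=1/L$ and $\mu_{i+1}\le\mu_i/L$, $i<L$, such that for all $\mu\le\mu_{i+1}$ and all $h,U$
$$
\varlimsup_N\Big[\sum_y\mathbf 1\{e_y\ge\mu_i/L\}\,\xi^\mu_y\Big]\le\frac1L .\tag{4.2}
$$
This is possible by Lemmas A.2(ii) and A.4.

The vectors $\xi^{\mu_i}$ are then almost orthogonal. Indeed, let $i<i'$ and $\beta=\mu_i/L$. By Lemma A.2(i),
$$
\xi_y^{\mu_i}\le C(e_y\wedge\beta)/\mu_i+C\,\mathbf 1\{e_y\ge\beta\}.
$$
Lemma A.2(iii), (3.8) and (4.2) give
$$
\Big[\sum_y\xi^{\mu_i}_y\xi^{\mu_{i'}}_y\Big]\le\frac CL\big(1+\mu_L^{-2}[\mathcal C]\big)+o(1).
$$
For $i=i'$ the same bound holds without the factor $1/L$. Hence $\xi=L^{-1}\sum_i\xi^{\mu_i}$ satisfies
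$$
\Big[\sum_y\xi_y^2\Big]\le\frac CL\big(1+\mu_L^{-2}[\mathcal C]\big)+o(1).\tag{4.3}
$$

We now average $M^N$ with weights that avoid concentrations. Let $\psi$ be smooth, with $0\le\psi\le1$, $\psi=1$ on $[0,1]$ and $\psi=0$ on $[2,\infty)$. Given numbers $H_x\in[1,2]$, $0\le x<N$, put
$$
\vartheta_x=\frac1L\sum_i\mathrm{av}_d\,\psi\Big(\frac{m_{x,d}}{\mu_i}\Big),\qquad
Y=\frac{\sum_xH_x\vartheta_xM^N(x/N)}{\sum_xH_x\vartheta_x}.
$$
Markov's inequality gives $N^{-1}\sum_x(1-\vartheta_x)\le2hK/\mu_L$. For small $h$ the denominator is therefore at least $N/2$. The oscillation of $M^N$ on a period is at most $K$, so $Y$ differs by at most $Ch/\mu_L$ from the same average with $\vartheta\equiv1$.

The process $Y$ has no jumps, and
$$
\dot Y=\frac{N^2}{\sum_xH_x\vartheta_x}\sum_xH_x\Big\{-\vartheta_xj_x+\big(M^N(x/N)-Y\big)A\vartheta_x\Big\}.
$$
Here $M^N(x/N)-Y$ is an even function of $z_t$, bounded by $K$. By (3.6), $\dot Y$ is a linear combination of currents with even coefficients. Collecting the terms that contain $p_y$, we obtain $\dot Y=N\sum_yv_y$, where $v_y$ is $y$-odd and
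$$
|v_y|\le C(\vartheta_yr_y+\vartheta_{y-1}r_{y-1}+\xi_y).
$$
Jensen's inequality gives $\sum_y(\vartheta_yr_y)^2\le CL^{-1}\sum_i\mathcal B_{\mu_i}$.

Apply (3.3), choosing the sign and the numbers $H_x$ separately on each interval. By (3.8) and (4.3),
$$
\sum_{i\le n}|\mathsf E(Y_{t_i''}-Y_{t_i'})|\le CL^{-1/2}+C\mu_L^{-1}[\mathcal C]^{1/2}+o(1).
$$
Use this with $H\equiv1$, and then with $H=2$ where $\mathsf E(M^N_{t_i''}-M^N_{t_i'})>0$ and $H=1$ elsewhere. The two choices control the $L^1$ norms. Taking $L$ large proves the lemma. ∎

*Proof of Theorem 4.1.* The variable $N\mathcal E$ has the gamma law with parameter $N$, so $\mathsf P(\mathcal E>K)\le2^N\mathrm e^{-KN/2}$. On $\{\mathcal E\le K\}$ we have $\|\partial_tM^N\|_1\le CN$. By the theorems of Helly and Arzelà–Ascoli, it suffices to show that for all $K$ and $\eta>0$
$$
\lim_{\delta\to0}\varlimsup_N\frac1N\log\mathsf P\Big(\sup_{|t''-t'|\le\delta}\|M^N_{t''}-M^N_{t'}\|_1\ge4\eta,\ \mathcal E\le K\Big)=-\infty .
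$$
Up to an error $\eta$, we may restrict $t',t''$ to a grid of mesh $N^{-2}$. The difference $M^N_{t''}-M^N_{t'}$ has variation at most $2K$ on a period. Up to another error $\eta$, its norm is therefore the maximum of its integrals against a fixed finite family of functions $H$ with $|H|\le1$.

If the assertion fails, there are, along a subsequence, deterministic $H,t',t''$ with $t''-t'\to0$ such that
$$
\mathsf P\Big(\int_0^1 H(M^N_{t''}-M^N_{t'})\,du\ge2\eta,\ \mathcal E\le K\Big)\ge\mathrm e^{-CN}.
$$
Conditioning on these events gives an admissible sequence. By (3.8), $[\mathcal C]\to0$ for every $h$. This contradicts Lemma 4.1 for small $h$. ∎

## 5. Upper bound for the local LDP

**Theorem 5.1.** *For every $M\in\mathbb C$,*
$$
\lim_{\delta\to0}\varlimsup_N\frac1N\log\mathsf P(\mathrm d(M^N,M)\le\delta)\le-I(M).
$$

We first introduce two changes of measure. A *field* is a function $H(t,u)$ that is smooth and periodic in $u$ and is a step function of $t$. Let $H_x$ be its mean over $[x/N,(x+1)/N]$, and put
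$$
G=\frac1{2\gamma}\sum_xH_xw_x,\qquad\mathcal R=\gamma\sum_x\big(\mathrm e^{\nabla_xG}-1-\nabla_xG\big)\ge0 .
$$
Let $Z^H_U$ be the exponential (3.5) with $b_x=\nabla_xG$. On an interval $[t',t'']$ where $H$ does not depend on $t$, the identities (3.1) give, pathwise on $\{\mathcal E\le K\}$,
$$
\frac{\log Z^H_{[t',t'']}}N=\int_0^1H(M^N_{t'}-M^N_{t''})\,du-\int_{t'}^{t''}\Big\{\frac1{2\gamma}\sum_x\partial_uH\Big(\frac xN\Big)\phi_x+N\mathcal R\Big\}dt+O\Big(\frac1N\Big).\tag{5.1}
$$
For a path with density $\rho\in L^2$ define
$$
J^H_{[t',t'']}(M)=\int_0^1H(M_{t'}-M_{t''})\,du-D\int_{t'}^{t''}\!\!\int(\rho\,\partial_uH+H^2\rho^2)\,du\,dt,
$$
and extend $J_U^H$ additively in $U$. By the Riesz theorem, $\sup_HJ^H_{[0,T]}$ is finite exactly when (2.1) holds. In that case
$$
J^H_U(M)=\frac1{4D}\int_U\!\int\big\{g^2-(g-2DH\rho)^2\big\}\,du\,dt,\tag{5.2}
$$
and the supremum is the second term of (2.2).

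For continuous $f<1$, let $Z_0^f$ be $\exp\{N\int f\,d\pi^N_0\}$ divided by its $\mathsf P$-mean. Then
$$
\frac1N\log Z_0^f=I_0^f(\pi_0^N)+o(1),\qquad I_0^f(\pi)=\int f\,d\pi+\int\log(1-f)\,du .\tag{5.3}
$$
Indeed, rescaling $(q_x,p_x)$ by $(1-f(x/N))^{-1/2}$ turns $\sum_x(1-f(x/N))e_x$ into $(1+o(1))\mathcal E$, and the Jacobian gives the last integral. Convex duality gives $\sup_fI_0^f=I_0$. Differentiating in $f$ shows that $f$ attains this supremum only if $\pi=du/(1-f)$.

**Lemma 5.1.** *Let $(\mathsf Q_N)$ be admissible, and suppose that $\mathrm d(M^N,M)\le\delta_N\to0$ holds $\mathsf Q_N$-a.s. Then $M$ has a density $\rho\in L^2$, and*
$$
\varlimsup_N\frac1N\mathsf E\log Z_U^H\le J^H_U(M)\quad\text{for all fixed }H,U,\tag{5.4}
$$
$$
\varliminf_N\frac1N\mathrm{Ent}(\mathsf Q_N|\mathsf P)\ge I(M).\tag{5.5}
$$

*Proof.* The bound (3.9) and the Cauchy–Schwarz inequality show that $\rho\in L^2$. For fixed $U$ and $h$,
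$$
\lim_N[\mathcal C]=\frac1{2h}\int_U\!\int\!\int_{h<|v|<2h}\rho(u)\rho(u+v)\,dv\,du\,dt\le\int_U\!\int\rho^2\,du\,dt .\tag{5.6}
$$
Letting $h\to0$ in Lemma 4.1 shows that $t\mapsto M_t$ is absolutely continuous in $L^1$.

By Lemma 3.2 with $W_x=N^{-1}\partial_uH(x/N)$ and $\widehat W_x=C/N$, we may replace $\phi_x$ by $\alpha e_x/2$ in the expectation of (5.1). So the terms of (5.1) that are linear in $H$ converge to those of $J^H_U$.

It remains to treat $\mathcal R$. We claim that for every $\varepsilon>0$ there is a finite union of intervals $U_\varepsilon$, with complement of measure less than $\varepsilon$, such that for $U\subset U_\varepsilon$
$$
\varlimsup_N\Big|[\mathcal R]-D\int_U\!\int H^2\rho^2\,du\,dt\Big|\le\varepsilon.\tag{5.7}
$$

Choose, in this order, a small $\eta$, a large $\ell$ and a small $\mu$. The set of times at which $\pi_t$ has an atom of mass at least $\mu/2$ is compact and has measure zero. Take $U_\varepsilon$ closed and disjoint from this set. By compactness, for small $h$ and large $N$ we have $e_x\le\mu$ and $m_{x,d}\le\mu$ throughout $U_\varepsilon$. Since $\nabla_xG=-\gamma^{-1}H_x\zeta_x+O(e_x/N)$, (3.9) gives
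$$
[\mathcal R]=\frac1{2\gamma}\Big[\sum_xH_x^2\zeta_x^2\Big]+O(\mu)+o(1).
$$

Let $\tilde r$ be defined like $r$, with tails of $k$ of total mass at most $\eta$ removed. For large $\ell$ we have $\langle\tilde r_0^2\rangle=1+O(\eta)$. Apply Lemma 3.2 with $W_x=H_x^2$, a constant $\widehat W$, $b=C\mu^2$ and
$$
g=\zeta_0^2-\frac\alpha2\,\frac{\tilde r_0^2}{\langle\tilde r_0^2\rangle}.
$$
This replaces $\zeta_x^2$ by $\alpha r_x^2/2$, with error at most $C\eta+C'\mu^2+o(1)$.

Next, $s_{x,d}\le2$ on $U_\varepsilon$ and $\mathcal B_\mu\le4\sum_xe_x^2$. By Lemma 3.3 and (3.9), replacing $r_x^2$ by $\mathrm{av}_d\,r_xr_{x+d}$ produces an error at most
$$
C[\mathcal A_\mu]^{1/2}\le C(C\eta+C'\mu^2)^{1/2}+o(1).
$$
Let $N\to\infty$ as in (5.6), and then $h\to0$. Since $\alpha/4\gamma=D$, this proves (5.7).

As $\mathcal R\ge0$, (5.7) implies (5.4). For (5.5), the entropy inequality applied to $Z_0^fZ^H_{U_\varepsilon}$ gives
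$$
\varliminf_N\frac1N\mathrm{Ent}(\mathsf Q_N|\mathsf P)\ge I_0^f(\pi_0)+J^H_{U_\varepsilon}(M)-\varepsilon .
$$
Absolute continuity of $M$ implies $J^H_{U_\varepsilon}\to J^H_{[0,T]}$ as $\varepsilon\to0$. Now take the supremum over $f$ and $H$. ∎

*Proof of Theorem 5.1.* Suppose the left side equals $-a>-\infty$. Along a subsequence there are $\delta_N\to0$ with $\mathsf P(\mathrm d(M^N,M)\le\delta_N)\ge\mathrm e^{-N(a+o(1))}$. Condition on these events and apply (5.5). ∎

## 6. Lower bound for the local LDP

**Theorem 6.1.** *For every $\widehat M\in\mathbb C$ and $\delta>0$,*
$$
\varliminf_N\frac1N\log\mathsf P(\mathrm d(M^N,\widehat M)\le\delta)\ge-I(\widehat M).
$$

Call a path *regular* if its density is bounded, its initial density is smooth and positive, and for some field $H$
$$
\partial_tM=D\,\partial_u^2M-2DH(\partial_uM)^2.\tag{6.1}
$$

**Lemma 6.1.** *The bound of Theorem 6.1 holds for regular $\widehat M$.*

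*Proof.* Let $H$ be the field of $\widehat M$ and put $f=1-1/\hat\rho_0$. Let $\tau$ be the first time at which $\|M_t^N-\widehat M_t\|_1\ge1$, or $T$ if there is none. Define
$$
d\widetilde{\mathsf P}=Z_0^fZ^H_{[0,\tau]}\,d\mathsf P .
$$
For large $K$ we have $\widetilde{\mathsf P}(\mathcal E\le K)\to1$. On this event the density is at most $\mathrm e^{CN}$, by (5.1) and (5.3). Theorem 4.1 therefore shows that $(M^N,\tau)$ is tight under $\widetilde{\mathsf P}$.

Given any subsequence, pass to a further one along which these laws converge. Let $(M,\tau_*)$ be a point in the support of the limit. If $\delta_N\to0$ slowly enough, the event
$$
\{\mathrm d(M^N,M)+|\tau-\tau_*|\le\delta_N\}
$$
has $\widetilde{\mathsf P}$-probability $\mathrm e^{-o(N)}$. Let $\mathsf Q_N$ be $\widetilde{\mathsf P}$ conditioned on it. This sequence is admissible, and
$$
\mathrm{Ent}(\mathsf Q_N|\mathsf P)=\mathsf E\log(Z_0^fZ^H_{[0,\tau]})+o(N).
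$$

Apply (5.4) on $[0,t]$ with $t<\tau_*$, or with $t=0$ if $\tau_*=0$. Bound the contribution of $[t,\tau]$ from above by (5.1) and $\mathcal R\ge0$, and let $t\uparrow\tau_*$. Together with (5.5), this gives
$$
I(M)\le\varlimsup_N\frac1N\mathrm{Ent}(\mathsf Q_N|\mathsf P)\le I_0^f(\pi_0)+J^H_{[0,\tau_*]}(M)\le I(M).\tag{6.2}
$$
So equality holds throughout. Hence $M_0=\widehat M_0$ and, by (5.2), $M$ solves (6.1) on $[0,\tau_*]$.

We show that the periodic function $\Delta=M-\widehat M$ vanishes on $[0,\tau_*]$. Suppose $\Delta_{t_0}=0$. Mollify the equation for $\Delta$ in $u$, multiply by the mollified $\Delta$, and pass to the limit. This yields
$$
\tfrac12\|\Delta_t\|_2^2+D\int_{t_0}^t\|\partial_u\Delta\|_2^2\,ds\le C\int_{t_0}^t\!\int|\Delta|\big(|\partial_u\Delta|^2+|\partial_u\Delta|\big)\,du\,ds .
$$
Monotone functions that converge in $L^1_{\rm loc}$ to a continuous function converge locally uniformly. Thus $\|\Delta_t\|_\infty\to0$ as $t\downarrow t_0$, and the first term on the right can be absorbed. Gronwall's inequality gives $\Delta=0$ on a right neighbourhood of $t_0$. By continuity, $\Delta=0$ on $[0,\tau_*]$.

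The definition of $\tau$ now forces $\tau_*=T$, so $M=\widehat M$. For large $N$, the law $\mathsf Q_N$ is carried by the ball $\{\mathrm d(M^N,\widehat M)\le\delta\}$. The $\mathsf P$-probability of this ball is therefore at least $\exp\{-\mathrm{Ent}(\mathsf Q_N|\mathsf P)\}$, and (6.2) completes the proof. ∎

*Proof of Theorem 6.1.* We may assume $I(\widehat M)<\infty$. By Lemma A.5, every ball around $\widehat M$ contains a ball around a regular path whose cost exceeds $I(\widehat M)$ by an arbitrarily small amount. Apply Lemma 6.1. ∎

## 7. Proof of the main result

*Proof of Theorem 2.1.* For $\theta\equiv1$, combine Theorems 4.1, 5.1 and 6.1 with Proposition 3.1.

For general $\theta$, the law of the process has density $Z_0^f$, with $f=1-1/\theta$, relative to the stationary law. We have $(1+\varepsilon)f<1$ for some $\varepsilon>0$, so (5.3) gives the moment condition of Varadhan's lemma [5, Section 4.3]. The LDP persists, with $I_0^f(\pi_0)$ subtracted from the rate function. This is (2.2). ∎

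*Proof of Corollary 2.1.* Apply the contraction principle to $M\mapsto\partial_uM$. Every pair $(\pi,g)$ in the infimum comes from a solution of (2.1): take the primitive of $\pi_t$ with $\int_0^1M_t\,du=-\int_0^t\!\int\rho g\,du\,ds$. ∎

*Proof of Corollary 2.2.* The rate function vanishes only if $\pi_0=\theta\,du$ and $g=0$. Its level sets are compact, so it is bounded away from zero outside any neighbourhood of this path. ∎

## 8. Appendix

**1. Local equilibrium.** The next lemma is an algebraic form of the parity argument of Fritz, Funaki and Lebowitz [9].

**Lemma A.1.** *Let $g$ be as in Lemma 3.2 and let $\eta>0$. There are local functions $f\in C^1$ and $v_y$ (finitely many, continuous and $y$-odd), all positively homogeneous of degree $2a$, and a finitely supported probability $(\lambda_y)$, such that*
$$
\Big|g-Af-\sum_yv_y\Big|\le\eta\sum_y\lambda_ye_y^a .
$$

*Proof.* Let $\Lambda=[-n,n]$, and let $\Omega$ be the restriction to $\Lambda$ of the matrix of $q\mapsto-F$. Put
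$$
\hat q=-\Omega^{-1}F_\Lambda,\qquad E_\Lambda=\tfrac12|p_\Lambda|^2+\tfrac12(\hat q,\Omega\hat q),\qquad\hat g=g(\hat q,p).
$$
By the maximum principle, $|q_x-\hat q_x|\le\alpha^{n-|x|}(|q_{-n-1}|+|q_{n+1}|)$. So for large $n$ the difference $g-\hat g$ is an error of the allowed form. After subtracting a small multiple of $p_0^{2a}$, we may assume $\langle\hat g\rangle=0$. Under $\langle\cdot\rangle$, the vector $(\hat q,p_\Lambda)$ has density proportional to $\mathrm e^{-E_\Lambda}$. Hence $\hat g$ has mean zero on the sphere $\{E_\Lambda=1\}$.

In the coordinates $(\Omega^{1/2}\hat q,p_\Lambda)$, the vector field $A_x$, $x\in\Lambda$, generates rotations of the plane spanned by $(\Omega^{1/2}\delta_x,0)$ and $(0,\delta_x)$. Since $\Omega_{x,x+1}\ne0$, the commutator of $A_x$ and $A_{x+1}$ generates rotations of $(p_x,p_{x+1})$. Further commutators give the whole orthogonal Lie algebra.

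The $A_x$ are skew-adjoint on the polynomials of any bounded degree on the sphere, and their common kernel consists of the constants. Thus every polynomial of mean zero has the form $\sum_xA_xf^x$. Approximate $\hat g$ uniformly on the sphere by such a polynomial, and extend the $f^x$ homogeneously. The error is an arbitrarily small multiple of $E_\Lambda^a\le C(\sum_\Lambda e_y)^a$.

Let $\mathcal S$ denote the average over all signs of the momenta. Let $f$ be the sum over $x$ of the component of $f^x$ that is odd in $p_x$ and even in the other momenta. The operator $A_y$ changes the parity in $p_y$ only, so $\mathcal SAf=\mathcal S\sum_xA_xf^x$. Finally, a local function annihilated by $\mathcal S$ is a finite sum of $y$-odd functions. ∎

**2. Estimates for the layers.** Recall (4.1) and $v_x=\mathrm{av}_d\,s_{x,d}^{-2}$. Put
$$
\Sigma_{y,R}=\min_\pm\sum_{i=0}^R\mathrm e^{i/\ell}e_{y\pm i}.
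$$

**Lemma A.2.** *The following hold with constants depending only on $\ell$.*

(i) $\xi_y^\mu\le C\min(1,e_y/\mu)$.

(ii) *If $k(R)e_y>2\mu$, then $\xi^\mu_y\le Ce_y/\Sigma_{y,R}$.*

(iii) *If $\beta\ge\mu$, then $\sum_y(e_y\wedge\beta)\xi_y^\mu\le C\beta\mathcal B_\mu/\mu^2$. In particular, $\sum_y(\xi^\mu_y)^2\le C\mathcal B_\mu/\mu^2$.*

(iv) $e_y\bar v_y\le C\mu$ *and* $\sum_y(e_y\bar v_y)^2\le C\mathcal B_\mu$.

*Proof.* In (i)–(iii) we may fix $d$ and omit it from the notation. Let $B=\{x:m_x\le2\mu\}$. For $x\in B$ we have $k(x-y)e_y\le r_x\le2\mu$. The values of $k$ not exceeding $t$ sum to at most $Ct$. This proves (i).

Under the hypothesis of (ii), every $x\in B$ satisfies $|x-y|>R$. Hence $k(x-y)\Sigma_{y,R}\le r_x\le2\mu$, and (ii) follows in the same way.

For (iii), call $y$ *far* if $m_y>3\mu$. If $y$ is not far, then
$$
e_y\xi_y^\mu\le e_y^2/\mu\le Cs_y^{-3}\varrho_y^2/\mu .
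$$
So it suffices to prove
$$
\sum_{x\in B}\ \sum_{y\text{ far}}k(x-y)e_y\le C\mathcal B_\mu/\mu,\tag{8.1}
$$
where $x$ ranges over one period.

Consider the terms with $y>x$. Let $x^*$ be the first far site to the right of $x$. By (3.6), $r_{x^*}\le m_{x^*}\le6\mu$, so
$$
\sum_{y\ge x^*}k(x-y)e_y\le6\mu\,\mathrm e^{-(x^*-x)/\ell}.
$$
Sum over all $x\in B$ with a given $x^*$. The result is at most $C\mu/l$, where $l$ is the distance from $x^*$ to the last point of $B$ before it. Over these $l$ steps, $m$ increases by at least $\mu$ and stays below $6\mu$. By (3.6) and Cauchy–Schwarz, these steps contribute at least $\mu^2/(Cl)$ to $\mathcal B_\mu$. Different $x^*$ give disjoint stretches. The terms with $y<x$ are treated in the same way, which proves (8.1).

For (iv), the inequality $s^{-2}\le\sum_{i\ge0}4^{-i}\mathbf 1\{m\le2^{i+1}\mu\}$ gives
$$
e_y\bar v_y\le\mu\sum_{i\ge0}2^{-i}\xi_y^{2^i\mu}.
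$$
Now use (i), (iii) and $\mathcal B_{2^i\mu}\le8^i\mathcal B_\mu$. ∎

**3. Tails of concentrations.** We adapt the logarithmic convexity of exponentially weighted norms (see [7]) to the average $\mathcal S$ over signs. For $s\in(0,\infty]$, define on $l^2(\mathbb Z)$
$$
(W_sP)_x=P_{x+1}-c\,\mathrm e^{-s}P_x+\mathrm e^{-2s}P_{x-1}.
$$
Let $B$ be the vector field $BP=f$, $Bf=W_sP$ on $l^2\times l^2$. Here $\mathcal S$ averages over the signs of the $P_x$.

**Lemma A.3.** *For each $s\in(0,\infty]$ there are bounded operators $\Theta$ and $\Gamma$, with $\Gamma$ symmetric and uniformly positive, such that the functions*
$$
\Phi=|P|^2+(f,\Gamma f),\qquad\Upsilon=\frac{(P,\Theta f)}{1+\Phi}
$$
*satisfy $\mathcal SB\Upsilon\ge c_0>0$ whenever $\Phi$ is large.*

*Proof.* Identify convolution operators with their symbols, and let $\int$ denote the mean over the circle. Put $W=W_s$, $\Gamma=(|W|+\delta)^{-1}$ and $\Theta_0=1+\overline W\Gamma$. Then $B\Phi=2(P,\Theta_0f)$ and
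$$
B\Upsilon=\frac{(f,\Theta f)+(P,\Theta WP)}{1+\Phi}-\frac{2(P,\Theta f)(P,\Theta_0f)}{(1+\Phi)^2}.\tag{8.2}
$$
The average $\mathcal S$ keeps the terms diagonal in $P$. By homogeneity, we need a positive lower bound on $\{\Phi=1\}$ for
$$
\Xi_\Theta=(f,\Theta f)+|P|^2\!\int\Theta W-2\sum_xP_x^2(\Theta f)_x(\Theta_0f)_x .
$$
This expression is linear in $\Theta$, and $\Xi_1\ge|f|^2-C|P|^2$. It therefore suffices to find $\delta>0$ and $c_1>0$ with $\Xi_{\Theta_0}\ge c_1|P|^2$. We then take $\Theta=\Theta_0+\varepsilon$ with small $\varepsilon$.

The function $|W|+\operatorname{Re}W$ is nonnegative, vanishes at the angle $\pi$ and is positive at $\pi/2$. So its mean $\tau_0$ is positive, and it has a nonzero Fourier coefficient of some order $i\ne0$. As $\delta\to0$, we have $\tau:=\int\Theta_0W\to\tau_0$.

Write $(\Theta_0f)_x=(y_x,\Gamma^{1/2}f)$, where $y_x=\Gamma^{-1/2}\Theta_0^*\delta_x$. The Gram matrix of the $y_x$ has symbol $|\Theta_0|^2/\Gamma$. As $\delta\to0$, this symbol converges uniformly to $2(|W|+\operatorname{Re}W)$.

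Put $a=|P|^2$ and $b=\max_x(\Theta_0f)_x^2/(2\tau)$. Cauchy–Schwarz gives $a+b\le1+o(1)$ as $\delta\to0$. Since $|\Theta_0-1|\le1$, we have $2\operatorname{Re}\Theta_0\ge|\Theta_0|^2$. Hence
$$
\Xi_{\Theta_0}\ge\tfrac12\big(|\Theta_0f|^2-2\tau b\big)+\tau(a+b-4ab),\tag{8.3}
$$
and the first term is nonnegative. If $a\le1/4$, the right side is at least $\tau a$.

Suppose that $a\ge1/4$ and $\Xi_{\Theta_0}\le o(1)$ along a sequence $\delta\to0$. The identity
$$
a+b-4ab=(a-b)^2+(a+b)(1-a-b)
$$
shows that $a,b\to1/2$ and that the first term in (8.3) tends to zero. Cauchy–Schwarz is then asymptotically an equality at the maximizing $x$, so $\Gamma^{1/2}f=\pm y_x/(2\sqrt{\tau_0})+o(1)$. But then $(\Theta_0f)_{x+i}$ stays away from zero, and so does the first term in (8.3). This is a contradiction. ∎

**Lemma A.4.** *Every admissible sequence has a subsequence such that, with $U=[0,T]$ and for all $\beta>0$,*
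$$
\lim_{R\to\infty}\varlimsup_N\Big[\sum_y\mathbf 1\{e_y\ge\beta\}\frac{e_y}{\Sigma_{y,R}}\Big]=0 .
$$

*Proof.* The configurations on $\mathbb Z$ with all $e_x\le K$ form a compact space in the product topology. Define measures on it by $\nu_N(g)=[\sum_yg_y]$. By (3.9), a subsequence converges vaguely on $\{e_0>0\}$ to a measure $\nu$ with $\nu(e_0\ge\beta)<\infty$ for all $\beta>0$.

By dominated convergence, it suffices to show that $\Sigma_{0,\infty}=\infty$ holds $\nu$-a.e. on each set $\{e_0>\beta\}$. The two directions are treated alike. We shall prove that, a.e. on this set,
$$
\varkappa:=\varliminf_{x\to-\infty}\frac1{|x|}\log\frac1{|p_x|+|F_x|}=0 .
$$

*Step 1: two limit relations.* In this step all functions are local and continuous, and vanish for $e_0<\beta$. At most $K/\beta$ translates of such a function are nonzero at a configuration of the ring. Apply Lemma 3.1 to sums of translates and let $N\to\infty$. For a finite family of $x$-odd functions $v_x$, and for $G\in C^1$, we get
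$$
\Big|\nu\Big(\sum_xv_x\Big)\Big|\le C\,\nu\Big(\sum_xv_x^2\Big)^{1/2},\qquad
|\nu(AG)|\le\frac K\lambda+C(\lambda,\sup|G|)\,\nu\Big(\sum_x(\nabla_xG)^2\Big).
$$
Call a sequence of finite families $(v^n_x)_x$ *null* if $\sum_x(v_x^n)^2$ is uniformly bounded and $v^n_x\to0$ pointwise for each $x$. Such a sequence tends weakly to zero in $L^2(\nu;l^2)$. Therefore:

(a) If $(v^n_x)$ is null and the $v_x^n$ are $x$-odd, then $\nu(\sum_xv_x^n)\to0$.

(b) If the $G_n$ are uniformly bounded and $(\nabla_xG_n)$ is null, then $\nu(AG_n)\to0$.

To see (b), suppose $\pm\nu(AG_n)\ge\delta>0$ along a subsequence. By Mazur's lemma, some convex combinations of these $G_n$ have $(\nabla_xG)$ tending strongly to zero. This gives $\delta\le K/\lambda$ for every $\lambda$, which is impossible.

*Step 2: neighbouring momenta do not vanish together.* Let $y$ be a local linear form, and let $\chi$ be a local $C^1$ function vanishing for $e_0<\beta$. Apply (b) to $n^{-1}\chi\arctan(ny)$. We get $\nu(\chi\,Ay\,\mathbf 1\{y=0\})=0$. Thus $Ay=0$ a.e. on $\{y=0,\ e_0>\beta\}$.

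Now $Ap_x=F_x$ and $AF_x=p_{x+1}+p_{x-1}-cp_x$. So, up to a null set, $p_x=p_{x+1}=0$ implies $p\equiv F\equiv0$. As $q$ is bounded, it also implies $q\equiv0$, contrary to $e_0>\beta$.

*Step 3: choice of weights.* Suppose that $\varkappa>0$ on a subset of $\{e_0>\beta\}$ of positive measure. Then one of two cases occurs.

- There is $s\in(0,\infty)$ such that $E=\{|\varkappa-s|<\varepsilon,\ e_0>\beta\}$ has positive measure for every $\varepsilon>0$. Fix a small $\varepsilon<s$ and put $s_n=s$.
- The set $E=\{\varkappa=\infty,\ e_0>\beta\}$ has positive measure. Put $s=\infty$ and $\varepsilon=0$. Numbers $s_n\to\infty$ will be chosen below.

For each $n$, take positive weights $a_x$ with
$$
\frac{a_{x-1}}{a_x}=\begin{cases}\mathrm e^{s_n+\varepsilon},&x>-n,\\ \mathrm e^{s_n-\varepsilon},&-n'<x\le-n,\\ 1/2,&x\le-n'.\end{cases}
$$
Put $P_x=a_xp_x$ and $f_x=\mathrm e^{-s_n/2}a_xF_x$, and let $\Phi,\Upsilon$ be as in Lemma A.3.

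We arrange that $a_x\to0$ for each fixed $x$, while $\Phi\to\infty$ in measure on $E$. In the first case, let $a_0\to0$ slowly enough; this works because $\varkappa<s+\varepsilon$. In the second case, put $a_{-n}=1$ and let $s_n\to\infty$ fast enough; this works by Step 2, applied to the sites $-n-2$ and $-n-1$.

Since $\varkappa>s_n-\varepsilon$ on $E$, we can next choose $n'>n+2$ so large that $\sum_{x\le1-n'}P_x^2\to0$ in measure on $E$. Finally, set $a_x=0$ outside a finite interval, so large that the weights at its ends tend to zero.

We now have
$$
\mathrm e^{-s_n/2}AP=f,\qquad\mathrm e^{-s_n/2}Af=W_sP+\mathsf r .
$$
The remainder satisfies $|\mathsf r|\le C\sqrt{1+\Phi}$ everywhere. On $E$, outside a set whose measure tends to zero, it satisfies $|\mathsf r|\le(C\varepsilon+o(1))\sqrt{1+\Phi}$. The gradient of $\Upsilon$ is $O((1+\Phi)^{-1/2})$. So for $G_n=\mathrm e^{-s_n/2}\Upsilon$, the functions $AG_n$ are uniformly bounded, and
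$$
AG_n=B\Upsilon+O(\varepsilon)+o(1)\quad\text{in measure on }E.\tag{8.4}
$$
The constants here do not depend on $\varepsilon$ or $n$.

*Step 4: the contradiction.* Let $\chi$ be as in Step 2, and even. Then
$$
\nabla_x(\chi G_n)=-2\chi\,\mathrm e^{-s_n/2}\,\frac{P_x(\Theta f)_x}{1+\Phi}
$$
is a null sequence, so $\nu(A(\chi G_n))\to0$ by (b).

Expand $G_nA\chi$ as a sum over $x$. The terms with $x$ outside the range of $A\chi$ are $x$-odd and form a null sequence. The finitely many other terms tend to zero. So (a) gives $\nu(G_nA\chi)\to0$, and hence $\nu(\chi AG_n)\to0$.

Likewise, the off-diagonal terms of (8.2), grouped by their first index, form a null sequence of $x$-odd functions after multiplication by $\chi$. Therefore $\nu(\chi(B\Upsilon-\mathcal SB\Upsilon))\to0$.

The set $E$ depends only on $q$ and the $p_x^2$. So $\mathbf 1_E$ is a limit in $L^1(\nu)$ of such functions $\chi$, and the last two limits hold with $\chi=\mathbf 1_E$. By (8.4) and Lemma A.3, $(c_0-C\varepsilon)\nu(E)\le0$. This is impossible for small $\varepsilon$. ∎

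**4. Approximation of the rate function.** The construction below is related to the doubling of variables in comparison principles for Hamilton–Jacobi equations (see [8]).

**Lemma A.5.** *If $I(\widehat M)<\infty$, there are regular paths $M^n\to\widehat M$ with $\varlimsup_n I(M^n)\le I(\widehat M)$.*

*Proof.* *Step 1: solutions of (6.1).* We use two classical facts from [13, Chapter V] about $\partial_tv=D\partial_u^2v+b(t,u,\partial_uv)$ with $|b|\le C(1+|\partial_uv|^2)$. For the nonlinearity in (6.1), smooth periodic data give a global classical solution on each interval where $H$ is constant in time. Also, a bounded solution has a Hölder norm controlled by $C$, its supremum and its initial datum.

Apply this to $v=M-\mathcal Eu$, with a fixed smooth increasing $M_0$ and all fields $|H|\le B$. By the maximum principle, $\rho\ge0$ and $v$ is uniformly bounded. The solutions are therefore equicontinuous.

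Multiplying the equation by $\mathrm e^{(4B+1)v}$ bounds $\rho$ in $L^2([0,T]\times\mathbb T)$. The energy identity for the difference of two solutions then gives $\|\rho-\rho'\|_{L^2}^2\le C\sup|M-M'|$. Thus the densities form a precompact set in $L^2$, and their squares are uniformly integrable.

*Step 2: a barrier.* Let $\hat\rho,\hat g$ correspond to $\widehat M$, and put $\mathcal I=\|\hat g\|^2_{L^2}/4D$. Fix $\varepsilon\in(0,1/2)$, put $\Lambda=(2\mathcal I+3)/\varepsilon$, and let $\kappa>0$ be small.

Let $M$ solve (6.1) and have the same total energy as $\widehat M$. For $h\in[0,1]$ define the periodic gaps and the penalty
$$
a_\pm=\varepsilon+h\pm\big(\widehat M_t(\cdot\pm h)-M_t\big),\qquad
\Psi=\Lambda h-\kappa\sum_\pm\int\log a_\pm\,du .
$$
Put $\Psi=\infty$ unless $a_\pm>0$ a.e. We have
$$
2\varepsilon\le a_++a_-\le C_1:=4+3\mathcal E .
$$
Write $b_\pm=\kappa/a_\pm$, $b=b_+-b_-$, $\hat\rho_\pm=\hat\rho(\cdot\pm h)$ and $X=\sum_\pm\int b_\pm^2(\hat\rho_\pm-\rho)^2du$.

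Suppose $h$ is constant and the gaps stay away from zero. The chain rule, justified by mollification in $u$, gives
$$
\dot\Psi=-\frac D\kappa X+\int\hat\rho\hat g\,\big(b_+(\cdot-h)-b_-(\cdot+h)\big)\,du-2D\int bH\rho^2du .
$$
Since $b_\pm\ge0$, the middle term is at most
$$
\frac{1+\varepsilon}{4D}\int\hat g^2+\frac D{1+\varepsilon}\sum_\pm\int b_\pm^2\hat\rho_\pm^2
\le\frac{1+\varepsilon}{4D}\int\hat g^2+D\Big(1-\frac\varepsilon4\Big)\int(b_+^2+b_-^2)\rho^2+C_\varepsilon X .
$$
As $\min_\pm b_\pm\le\kappa/\varepsilon$, we have $(1-\varepsilon/4)(b_+^2+b_-^2)\le b^2+C_\varepsilon\kappa^2$. Also $\kappa^2\int\rho^2\le2\kappa^2\int\hat\rho^2+2C_1^2X$. For small $\kappa$, all the terms with $X$ are absorbed, and
$$
\dot\Psi+D\int H^2\rho^2\le\frac{1+\varepsilon}{4D}\int\hat g^2+C_\varepsilon\kappa^2\int\hat\rho^2+D\int(b-H)^2\rho^2 .\tag{8.5}
$$

*Step 3: minimizing in $h$ keeps the gaps open.* Let $\widehat M_t$ be absolutely continuous, and suppose that $\Psi$ has a finite minimum at some $h<1$. Increasing $h$ and using Fatou's lemma, we obtain
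$$
\kappa\int\frac{1+\hat\rho_\pm}{a_\pm}\,du\le\Lambda .
$$
In particular $\max a_\pm\ge\kappa/\Lambda$. Moreover $\pm\partial_ua_\pm\le\hat\rho_\pm$, so by periodicity the oscillation of $\log a_\pm$ is at most $\Lambda/\kappa$. Thus
$$
a_\pm\ge a_*:=\min\big(\varepsilon,\ (\kappa/\Lambda)\mathrm e^{-\Lambda/\kappa}\big).\tag{8.6}
$$

*Step 4: the feedback.* Start with $h=\varepsilon/\Lambda$. Let $M_0$ be the convolution of $\widehat M_0$ with an even mollifier supported in $[-h,h]$. Then $\rho_0$ is smooth and positive, and $I_0(\pi_0)\le I_0(\hat\pi_0)$ by Jensen's inequality. Also $a_\pm\ge\varepsilon$ at time zero.

Put $B=\kappa/a_*$. Take a fine partition of $[0,T]$ at whose interior points $\widehat M_t$ is absolutely continuous. At each interior point, reset $h$ to a minimizer of $\Psi$ on $[0,1]$; this does not increase $\Psi$. On each interval of the partition, keep $h$ fixed. Let $H$ on that interval be a smooth $L^1$-approximation, with $|H|\le B$, of the function $b$ at the left endpoint.

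The path $\widehat M$ is uniformly continuous in $L^1$. By monotonicity it is also uniformly continuous in the Lévy distance. Together with the equicontinuity from Step 1, this has two consequences on any interval that starts with (8.6). If the mesh is small, then $a_\pm\ge a_*/2$ on the whole interval. Also $\|b-H\|_1$ is uniformly small there.

Uniform integrability of $\rho^2$ now makes the time integral of the last term in (8.5) less than $\varepsilon$. Initially $\Psi\le\varepsilon+2\kappa\log(1/\varepsilon)$, and always $\Psi\ge\Lambda h-2\kappa\log C_1$. If $\kappa$ was chosen small enough, (8.5) gives
$$
\Lambda h+D\int_0^t\!\!\int H^2\rho^2\,du\,ds\le(1+\varepsilon)\mathcal I+3\varepsilon .
$$
In particular, the next minimizer satisfies $h\le\varepsilon$. So (8.6) holds again, and the construction continues up to time $T$.

The resulting path $M$ is regular, and $I(M)\le I(\widehat M)+\varepsilon(\mathcal I+3)$. The inequalities $a_\pm\ge0$ and $h\le\varepsilon$ give $\mathrm d(M,\widehat M)\le C\varepsilon$. ∎

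## References

1. C. Bernardin, Diffusion of energy in chains of oscillators with bulk noise, arXiv:1407.7023.
2. C. Bernardin, V. Kannan, J. L. Lebowitz, J. Lukkarinen, Harmonic systems with bulk noises, *J. Stat. Phys.* 146 (2012).
3. L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio, C. Landim, Macroscopic fluctuation theory, *Rev. Mod. Phys.* 87 (2015).
4. L. Bertini, D. Gabrielli, J. L. Lebowitz, Large deviations for a stochastic model of heat flow, *J. Stat. Phys.* 121 (2005).
5. A. Dembo, O. Zeitouni, *Large Deviations Techniques and Applications*, 2nd ed., Springer, 1998.
6. M. D. Donsker, S. R. S. Varadhan, Large deviations from a hydrodynamic scaling limit, *Comm. Pure Appl. Math.* 42 (1989).
7. L. Escauriaza, C. E. Kenig, G. Ponce, L. Vega, Hardy's uncertainty principle, convexity and Schrödinger evolutions, *J. Eur. Math. Soc.* 10 (2008).
8. J. Feng, T. G. Kurtz, *Large Deviations for Stochastic Processes*, Amer. Math. Soc., 2006.
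9. J. Fritz, T. Funaki, J. L. Lebowitz, Stationary states of random Hamiltonian systems, *Probab. Theory Related Fields* 99 (1994).
10. D. Heydecker, Pathological large deviations of the KMP process in dimension $d\ge2$, arXiv:2605.26652.
11. C. Kipnis, S. Olla, S. R. S. Varadhan, Hydrodynamics and large deviation for simple exclusion processes, *Comm. Pure Appl. Math.* 42 (1989).
12. T. Komorowski, S. Olla, M. Simon, The hydrodynamic limit for the energy transport in a stochastically perturbed harmonic chain of oscillators, arXiv:2609.11229.
13. O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, *Linear and Quasilinear Equations of Parabolic Type*, Amer. Math. Soc., 1968.
14. R. Liptser, Large deviations for two scaled diffusions, *Probab. Theory Related Fields* 106 (1996).
15. J. Lukkarinen, Thermalization in harmonic particle chains with velocity flips, *J. Stat. Phys.* 155 (2014).
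16. T. J. Lyons, W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, *Astérisque* 157–158 (1988).
17. M. Simon, Hydrodynamic limit for the velocity-flip model, *Stochastic Process. Appl.* 123 (2013).
18. S. R. S. Varadhan, Scaling limits for interacting diffusions, *Comm. Math. Phys.* 135 (1991).
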